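# Partial regularity of Brakke flows without the unit density hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost every time slice of an integral Brakke flow is smooth outside a closed set of measure zero, and that the motion law holds classically on the smooth part. Multiplicity, dimension and codimension are arbitrary. Smooth forcing terms and Riemannian ambient spaces are allowed. Examples show that, at higher multiplicity, one can neither ask for space-time neighbourhoods nor allow merely Hölder forcing.

## 1. Introduction

Let $1\le k<n$, and identify $k$-planes $S\subset\mathbb R^n$ with orthogonal projections. Let $u(z,t,S)\perp S$ be a smooth vector field. An *integral Brakke flow with forcing $u$* is a family of $k$-varifolds $V_t$ in an open subset of $\mathbb R^n$ with the following properties. The weights $\mu_t$ are locally uniformly bounded. For a.e. $t$, $V_t$ is integral and has generalized mean curvature $h$. With $d\mu=d\mu_t\,dt$, we have $h\in L^2_{loc}(\mu)$ and
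$$\mu_t(\phi)\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int \phi_t+(\nabla\phi-\phi h)\cdot(h+u)\,d\mu\qquad(0\le\phi\in C^1_c,\ t_1<t_2).\tag{1.1}$$
This includes Brakke's flow ($u=0$), transport terms $u=S^\perp u_0(z,t)$, and flows in Riemannian manifolds [T, §7].

**Known results.** Suppose the multiplicity is $1$ almost everywhere. Completing work of Brakke [B] and Kasai–Tonegawa [KT], Tonegawa [T] proved that for a.e. $t$ the flow is a classical $C^{2,\alpha}$ solution near $\mathcal H^k$-a.e. point of $\operatorname{spt}\mu_t$, even for $u_0\in C^\alpha$. The later improvements [ST, DGS, Mo] also concern multiplicity one. For arbitrary multiplicity, the best result I know is that of Liu–Workman [LW]: the flow is parabolically rectifiable and has a unique static planar tangent flow almost everywhere.

For stationary integral varifolds, Brena–De Lellis–Franceschini [BDF] proved $C^\infty$ rectifiability. The preprint [O1] proves almost everywhere regularity in Euclidean spaces and round spheres, and [O2] bounds the dimension of the singular set in the Euclidean case.

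We remove the unit density hypothesis for flows.

**Theorem A.** *Let $\{V_t\}$ be an integral Brakke flow with smooth forcing. For a.e. $t$ there is a relatively closed set $G_t\subset\operatorname{spt}\mu_t$ with $\mathcal H^k(G_t)=0$ such that every other point of $\operatorname{spt}\mu_t$ has a neighbourhood $O$ with these properties.*

1. *In $O$, $V_t=Q|\Sigma_t|$ for a positive integer $Q$ and a $C^\infty$ embedded submanifold $\Sigma_t$.*
2. *$\Sigma_t$ belongs to a $C^2$ family $\Sigma_s$ whose normal velocity at $s=t$ is $h+u$. For $s$ near $t$, each point of $O$ lying on one of the sets $\Sigma_s$, $\operatorname{spt}\mu_s$ is within $C\exp(-c|s-t|^{-1/5})$ of the other.*

Where $Q=1$, the local regularity theorem of [T] then gives smoothness in a space-time neighbourhood. Static flows give the following extension of [O1].

**Corollary B.** *The singular set of a stationary integral $k$-varifold in any smooth Riemannian manifold is $\mathcal H^k$-null.*

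Theorem A differs in form from Tonegawa's theorem in two ways, and both are necessary.

**Proposition C.** *(a) Let $\mathcal T\subset\mathbb R$ be closed and nowhere dense, possibly of positive measure. There is an integral Brakke flow in a slab, with $u=0$, such that for every $t\in\mathcal T$ the slice $V_t$ is a double plane, no point of which has a space-time neighbourhood where the support is a single graph.*

*(b) Theorem A(1) fails for a transport term that is $\alpha$-Hölder for every $\alpha<1$.*

**Method and credit.** Sections 2 and 3 prove a one-sided comparison of mass and tilt for varifolds with mean curvature in $L^2$. The plan of §2 is taken from [O1]: the signed quantity, induction on multiplicity, selection of points with a nonnegative cumulative heat integral, merging of heights, and packing. Time slices are not stationary, so we give a complete proof, using Hopf's maximal ergodic lemma and a capacity estimate. No result of [O1, O2] is assumed.

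Section 5 constructs a moving centre manifold, following ideas of [Al, BDF, O1, O2]. Section 6 derives a Carleman estimate directly from (1.1), with a weight modelled on those of [P, EF].

Taking the product with a line, we may assume $k\ge2$. Constants $c,C$ depend on $n,k,Q$ and, later, on fixed bounds for the flow. Basic varifold theory is in [A, S].

## 2. Mass and tilt in a flat cylinder

### 2.1 Statement

Write $z=(x,y)\in\mathbb R^k\times\mathbb R^{n-k}$, $T=\mathbb R^k\times\{0\}$ and $\mathbf C_r(x)=B_r(x)\times\mathbb R^{n-k}$. Let $V$ be an integral varifold in $\mathbf C_8$ with bounded support, weight $\mu$ and tangent plane $S$. Fix an integer $Q\ge1$ and put
$$\mathsf B=TS^\perp T,\qquad p^2=\operatorname{tr}\mathsf B=\sum_\alpha|S\nabla y^\alpha|^2,$$
$$E=T_\#(p^2\mu),\qquad M=T_\#\mu-Q\,dx,\qquad \Phi=2M-E,\qquad \nu=|M|+E .$$

Call $f$ *tame* if $f(m)\le\exp_j(C\log_jm)$ for some $j,C$ and all large $m$, where subscripts denote iteration. Products and compositions of tame functions are tame, and so is $\exp f(C\log m)$. Tame functions are $e^{o(m)}$. We take them increasing, with $f(m)\ge m$.

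**Theorem 2.1.** *There is a tame $f$, depending on $n,k,Q$, such that if $m\ge1$ and $\nu(B_8)\le e^{-f(m)}$, then*
$$\int\phi\,d\Phi\le\|\phi\|_{C^2}\big(e^{-m}\nu(B_8)+e^{f(m)}\|\delta V\|(\mathbf C_8)\big)\qquad(0\le\phi\in C^2_c(B_1)).$$

We argue by induction on $Q$. Let $f_-$ work for all smaller multiplicities, and let $i_*=(Q-1)(n-k)$. With a large constant $C_*$ fixed in §2.6, define for $0\le i\le i_*$
$$D_0=m,\quad \sigma_i=D_i^{C_*},\quad \gamma_i=4f_-(100k\log\sigma_i),\quad D_{i+1}=e^{2\gamma_i},\qquad \iota=\exp(-\sigma_{i_*}^2).$$
All $D_i,\sigma_i$ are tame in $m$. It therefore suffices to prove, for large $m$ and $\nu(B_8)\le\iota^{k+2}$, that
$$\int\phi\,d\Phi\le C\|\phi\|_{C^2}\big(e^{-m}\nu(B_8)+\iota^{-1}\|\delta V\|(\mathbf C_8)\big).\tag{2.1}$$

### 2.2 Heights and Gaussian identities

Let $\mathcal G$ be the set of $z\in\mathbf C_7$ with $\mu(B_r(z))\ge cr^k$ for all $r\le1$. By monotonicity, it contains almost every $z\in\mathbf C_7$ at which $\|\delta V\|(B_r(z))\le\mu(B_r(z))$ for all $r\le1$. By Besicovitch's theorem, the measure
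$$\beta=T_\#\big(\|\delta V\|+\mu\llcorner(\mathbf C_7\setminus\mathcal G)\big)$$
has mass at most $C\|\delta V\|(\mathbf C_8)$.

Let $G_\tau$ be the heat kernel of $\mathbb R^k$. For a measure $\omega$ on $B_8$, extended by zero, put
$$\omega_\tau=G_\tau*\omega,\qquad \omega^*(x,r)=\sup_{\rho>r}\rho^{-k}|\omega|(B_\rho(x)).$$
If $\omega\ge0$, then $\omega^*(x,r)$ is comparable to $\sup_{\tau\ge r^2}\omega_\tau(x)$.

We use Almgren's Lipschitz approximation ([Al, Ch. 3], [B, 5.4], [Me, 5.7]).

**(L)** *Suppose $\mu(\mathbf C_1)\le\Lambda$ and $\epsilon=E(B_8)+\|\delta V\|(\mathbf C_8)\le\epsilon_0(\Lambda)$. Then, for some integer $Q'\ge0$, $V$ coincides over a set $X\subset B_2$ with the graph of a 1-Lipschitz $Q'$-valued map, and $|B_2\setminus X|+\mu(\mathbf C_2\setminus T^{-1}X)\le C\epsilon$.*

The usual statement assumes a mass bound on a larger cylinder. This follows by testing $\delta V$ with horizontal fields.

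If $Q'=Q$, then $|M|(B_2)\le C\epsilon$, which forces $Q'=Q$ at half the scale as well. Hence, when $x\in B_2$ and $(E^*+\beta^*)(x,r)$ is small, (L) applies with $Q'=Q$ down to radius $r$, and
$$|M|(B_{2\rho}(x))\le C(E+\beta)(B_{8\rho}(x))\qquad(r\le\rho\le\tfrac12).\tag{2.2}$$

Let $x\in B_2$ and $\tau=r^2\le\iota^{1/2}$, and let $\lambda\ge\iota^{1/4}$ be small. Call $(x,\tau)$ *$\lambda$-flat* if $E_{\tau'}(x)\le\lambda$ for all $\tau'\ge\tau$ and $\beta^*(x,r)\le\iota^{1/2}$. Write $\xi=Tz-x$, $G=G_\tau(\xi)$ and $q=2+4/k$.

**Lemma 2.2.** *A $\lambda$-flat pair has heights $c_1^\alpha\le\dots\le c_Q^\alpha$, continuous in $\tau$, which change by at most $C\sqrt{\lambda\tau}$ between overlapping balls of comparable radii. With $\mathsf d=\max_\alpha\min_j|y^\alpha-c_j^\alpha|$:*

*(a) $\mathsf d\le C\rho\lambda^{1/(k+2)}$ on $\mathcal G\cap\mathbf C_\rho(x)$ for $r\le\rho\le\frac1{10}$;*

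*(b) $\int\min(\mathsf d,r)^qG\,d\mu\le C(\lambda\tau)^{q/2}$;*

*(c) $|\int\zeta(y^\alpha)G\,d\mu-\sum_j\zeta(c_j^\alpha)|\le C(\lambda+\sqrt{\lambda\tau}\operatorname{Lip}\zeta)$ for $0\le\zeta\le1$.*

*Proof.* Apply (L) on $B_\rho(x)$. Order the $\alpha$-th coordinates of the $Q$ values, and extend these 1-Lipschitz functions to the ball. Their Dirichlet integrals are at most $C\lambda\rho^k$. For dyadic $\rho$, define the heights as their means, and interpolate in between. Two approximations agree on most of their common domain, so Poincaré's inequality compares their heights.

The same inequality gives $\mu(\mathbf C_{2\rho}(x)\cap\{\mathsf d>b\})\le C\lambda\rho^{k+2}b^{-2}$ for $b\le\rho$. A point of $\mathcal G\cap\mathbf C_\rho(x)$ with $\mathsf d>2b$ contributes $cb^k$ to this mass. This proves (a).

For (b), use Sobolev's inequality over $X$. Over its complement use (a), the identity $1+q/(k+2)=q/2$, and $\beta^*\le\lambda^2$. Then sum over dyadic annuli. Poincaré's inequality gives (c) in the same way. ∎

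A dot denotes $\tau\partial_\tau$. Put $\mathcal R=\frac14\int\mathsf B(\xi,\xi)G\,d\mu\ge0$. For $F=F(y)$ we have $|\nabla F\cdot S\xi|\le|\nabla F|\,\mathsf B(\xi,\xi)^{1/2}$. Test $\delta V$ with $F\nabla G$ and $G\nabla F$, cut off at unit distance from $x$. If $\beta^*(x,r)\le\iota^{1/2}$, this gives
$$\Big(\int FG\,d\mu\Big)^{\displaystyle\cdot}=\frac12\int\nabla F\cdot S\xi\,G\,d\mu+\int F\Big(\frac{\mathsf B(\xi,\xi)}{4\tau}-\frac{p^2}2\Big)G\,d\mu+O(\iota^{1/2}\sup|F|),\tag{2.3}$$
$$\tau\int S:\nabla^2F\,G\,d\mu=\frac12\int\nabla F\cdot S\xi\,G\,d\mu+O(\iota^{1/2}r\sup|\nabla F|).\tag{2.4}$$
Taking $F=1$,
$$\dot M_\tau=\mathcal R/\tau-\tfrac12E_\tau+O(\iota^{1/2}),\qquad (2\tau M_\tau)^{\displaystyle\cdot}=\tau\Phi_\tau+2\mathcal R+O(\iota^{1/2}\tau).\tag{2.5}$$

### 2.3 Energy in wide gaps

**Lemma 2.3.** *Let $\sigma=\sigma_i$ and $\gamma=\gamma_i$. Suppose $x\in B_1$, $\tau\le\iota$, $\beta^*(x,0)\le\iota$, and $(x,\tau)$ is $\lambda$-flat with $e^{-\sigma}\le\lambda\le e^{-2\gamma}$. Put $\rho=e^\gamma\sqrt{\lambda\tau}$. If $c_{j+1}^\alpha-c_j^\alpha\ge\rho/2$ for some $\alpha,j$, then*
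$$\Phi_\tau(x)+\sigma^{-3}E^{\rm far}_\tau(x)\le\sigma^{-10}\lambda,\qquad\text{where } E^{\rm far}=T_\#(p^21_{\{\mathsf d\ge\rho/10\}}\mu).$$

*Proof.* Rescale to $x=0$, $\tau=1$, and set
$$\tau_-=e^\gamma\lambda,\qquad\tau_+=e^{-\gamma/(10k)},\qquad b=e^{\gamma/2}\lambda .$$
Note that $e^\gamma\ge\sigma^{400k}$, $\gamma=\sigma^{o(1)}$ and $\log(1/\tau_-)\le\sigma$. *Negligible* will mean $O(\sigma^{-11}\lambda)$.

For $x'\in B_{2\gamma}$ we have $\beta^*(x',\sqrt{\tau_-})\le\iota^{1/2}$ and $\nu^*(x',\sqrt{\tau_+})\le e^{\gamma/5}\lambda$. So the heights at $(x',\tau_+)$ are within $o(\rho)$ of those at $(0,1)$. Define functions of $x'$ by
$$\mathbf A=\int_{\tau_-}^{\tau_+}\mathcal R\,\frac{d\tau}\tau,\qquad U=-\int_{\tau_-}^{\tau_+}\Phi_\tau\,d\tau .$$
The heat equation and (2.5) give
$$\Delta U=\Phi_{\tau_-}-\Phi_{\tau_+},\qquad U=2\mathbf A+2\tau_-M_{\tau_-}+o(b).\tag{2.6}$$
Call $x'$ *calm* if $\mathbf A+\tau_-|M_{\tau_-}|\le\sigma^2b$ there.

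*Step 1: the integral of $(\Phi_{\tau_-})_++E^{\rm far}_{\tau_-}$ over the calm set is negligible.*

At a calm point, (2.5) gives $\int_{\tau_-}^{\tau_+}E_\tau\,d\tau/\tau\le C\sigma^2e^{-\gamma/2}$. Since $\tau^{k/2}E_\tau$ increases, $(x',\tau_-)$ is $e^{-\gamma/3}$-flat.

Let $0\le\zeta\le1$ with $\operatorname{Lip}\zeta\le200/\rho$. By (2.3), $\int\zeta(y^\alpha)G\,d\mu$ changes between $\tau_-$ and $\tau_+$ by at most
$$C\rho^{-1}\sqrt{\sigma\mathbf A}+C\sigma^2e^{-\gamma/2}=o(1).$$
By Lemma 2.2(c), used in each coordinate with monotone $\zeta$, the heights at $(x',\tau_-)$ are within $\rho/50$ of those at $(0,1)$.

Let $R=\gamma\sqrt{\tau_-}=o(\rho)$. By Lemma 2.2(a), the set $\mathcal G\cap\mathbf C_{8R}(x')$ misses $\{\mathsf d\ge\rho/10\}$. So the latter set has mass at most $C\iota^{1/2}R^k$ in this cylinder. Cut $V$ along a suitable level of $y^\alpha$ near the middle of the gap [A, 4.10]. The two pieces have first variation at most $C\iota^{1/2}R^{k-1}$. By (L) they have multiplicities $j$ and $Q-j$, and their measures $\nu$ give $B_{8R}(x')$ mass at most
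$$C(E+\beta)(B_{32R}(x'))\le Ce^{-\gamma/3}R^k.$$

Apply the induction hypothesis to both pieces, with parameter $100k\log\sigma$ and test function $G_{\tau_-}$ cut off inside $B_R(x')$. Adding the Gaussian tail, we obtain
$$\big((\Phi_{\tau_-})_++E^{\rm far}_{\tau_-}\big)(x')\le\gamma^C\big(\sigma^{-100}R^{-k}E(B_{32R}(x'))+e^\gamma\iota^{1/2}\big)+Ce^{-c\gamma^2}\nu_{2\tau_-}(x').$$
The integral of the right side over $B_{2\gamma}$ is negligible.

*Step 2: a negative term.* Let $\varphi$ be $G_{1-\tau_-}$ cut off between $B_{\gamma+1}$ and $B_{2\gamma}$. Let $\chi=\min(1,(U/b-1)_+)$. By (2.6), a point where $\chi<1$ and $\Phi_{\tau_-}>0$ is calm, because $M_{\tau_-}>0$ there. Integrating by parts twice,
$$\int\varphi\chi\Phi_{\tau_-}\le-b\int\varphi|\nabla\chi|^2+\int|U||\Delta\varphi|+\int\varphi\chi|\Phi_{\tau_+}| .$$
The last two terms are negligible, since $\int_{B_{2\gamma}}|U|\le C\gamma^k\tau_+\lambda$ and $\chi\le|U|/b$. With Step 1,
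$$\Phi_1(0)+b\int\varphi|\nabla\chi|^2\le C\sigma^{-11}\lambda.\tag{2.7}$$

*Step 3: the remaining points.* Let $x'\in B_\gamma$ not be calm, and let $C_1,C_2$ be large constants. By (2.2), there is a largest $r\in[C_2\sqrt{\tau_-},1]$ with $E(\overline B_r(x'))\ge C_1br^{k-2}$. Indeed, otherwise $\mathcal R\le Cb$ at every scale in $[\tau_-,\tau_+]$ and $\tau_-|M_{\tau_-}|\le Cb$. We have $r\le\sqrt{\tau_+}$.

For $x''\in B_r(x')$,
$$\mathbf A(x'')\ge cr^{-k}\int_{\overline{\mathbf C}_r(x')}\mathsf B(Tz-x'',Tz-x'')\,d\mu .$$
The right side is a nonnegative quadratic polynomial in $x''$ with Laplacian at least $cC_1br^{-2}$. It is therefore at least $cC_1b$ on half of $B_r(x')$. By (2.2) and the maximality of $r$, the mean of $\tau_-|M_{\tau_-}|$ on this ball is at most $CC_1C_2^{-2}b$. For suitable $C_1,C_2$, (2.6) then gives $\chi=1$ on a quarter of the ball.

The mean of $\chi$ on $B_{\sqrt{\tau_+}}(x')$ is $o(1)$, and there are $O(\sigma)$ dyadic radii in between. By Poincaré's inequality, one of them, $r'$, satisfies
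$$b\int_{B_{r'}(x')}|\nabla\chi|^2\ge c\sigma^{-2}b\,r'^{\,k-2}\ge c\sigma^{-2}\int_{B_{5r'}(x')}E_{\tau_-}.$$
The weight $\varphi$ is comparable to a constant on these balls. By Vitali's lemma, the integral of $\varphi E_{\tau_-}$ over the non-calm part of $B_\gamma$ is at most $C\sigma^2b\int\varphi|\nabla\chi|^2$. Combine this with Step 1 and (2.7). ∎

### 2.4 Selection of points

Let $\eta=e^{-m}$ and $\Omega=\{\nu^*(\cdot,0)>\eta^{k+1}\}$. Off this open set, $\nu$ has density $O(\eta^{k+1})$. The Jacobian of $T|_S$ is $1-p^2/2+O(p^4)$. By the area formula and integrality, almost every fibre over $B_8\setminus\Omega$ has $Q$ points counted with multiplicity, each with $p^2\le C\eta$. Hence
$$\Phi\le C\eta E\quad\text{off }\Omega.\tag{2.8}$$

Put $r_0(x)=\eta\operatorname{dist}(x,\Omega^c)$ and $\tau_0=r_0^2$. For $x\in\Omega$,
$$c\eta^{k+1}\le\nu^*(x,r_0(x))\le C\eta.\tag{2.9}$$
The upper bound uses the nearest point of $\Omega^c$. The lower bound follows by covering $B_{r_0/\eta}(x)\subset\Omega$ with balls of density greater than $\eta^{k+1}$ and applying Vitali's lemma.

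Define $\tilde\Phi$ by spreading the mass of $\Phi$ at each $x'\in\Omega$ with the kernel $G_{\tau_0(x')}$, truncated at radius $\eta^{-1/2}r_0(x')$. Then $\tilde\Phi=\Phi$ off $\Omega$, and $|\int\phi\,d(\Phi-\tilde\Phi)|\le C\eta\|\phi\|_{C^1}\nu(B_8)$. For $x\in\Omega$, $\tau\ge0$ and $r^2=\tau+\tau_0(x)$, we have
$$|\tilde\Phi_\tau(x)-\Phi_{r^2}(x)|\le C\eta\,\nu^*(x,r).\tag{2.10}$$
Indeed, if $|x-x'|\le4r\eta^{-1/2}$, then $\tau+\tau_0(x')=r^2(1+O(\eta|x-x'|/r))$, and truncation changes the kernel by $O(e^{-c/\eta}r^{-k})$. Mass from any other $x'$ stays at distance at least $|x-x'|/2$ from $x$ and contributes only a Gaussian tail. In particular, $\tilde\Phi$ is a function with $|\tilde\Phi|\le1$.

Let $v=\sup_{0\le\tau\le\iota}\int_0^\tau(-\tilde\Phi_{\tau'})\,d\tau'$. We use the following form of Hopf's maximal ergodic lemma:
$$\int\phi\tilde\Phi\le\int v\Delta\phi+\int_{\{v=0\}}\phi\tilde\Phi_+ .\tag{2.11}$$
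To prove it, suppose first that $\tilde\Phi$ is smooth, so that $v$ is semiconvex. Where $v>0$, a maximizing $\tau$ has $\tilde\Phi_\tau\le0$, and hence $\Delta v\ge\tilde\Phi-\tilde\Phi_\tau\ge\tilde\Phi$ almost everywhere. Where $v=0$ we have $\Delta v\ge0$. The singular part of $\Delta v$ is nonnegative, so (2.11) follows. In general, mollify $\tilde\Phi$. The corresponding functions $v$ converge uniformly.

Now $\|v\|_{L^1}\le C\iota\,\nu(B_8)$ and $|\{\beta^*(\cdot,0)>\iota\}|\le C\beta(B_8)/\iota$. Thus (2.1) follows once we prove
$$|\mathcal B|\le Ce^{-m}\nu(B_8),\qquad\mathcal B=\{x\in\Omega\cap B_1:\ v(x)=0,\ \tilde\Phi(x)\ge0,\ \beta^*(x,0)\le\iota\}.\tag{2.12}$$

### 2.5 A reverse Hölder inequality at the selected points

Fix $x\in\mathcal B$. In the rest of §2, $t=\log\tau\ge t_0=\log\tau_0(x)$. Put
$$\lambda(t)=\sup_{\tau'\ge\tau}E_{\tau'}(x),\qquad a=\tau\lambda,\qquad\bar a(t)=\max_{[t_0,t]}a,\qquad J=\tau E_\tau(x),$$
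$$K=\int_{\tau_0}^\tau\Phi_{\tau'}(x)\,d\tau',\qquad A=(\tau_0M_{\tau_0}(x))_++\int_{t_0}^t\mathcal R .$$
By (2.2) and (2.9), $c\eta^{k+1}\le\lambda(t_0)\le C\eta$. We consider only $t$ with $\lambda(t)\ge e^{-\sigma}$, where $\sigma$ is one of the $\sigma_i$. Then $\tau\le\iota$ and $(x,\tau)$ is $\lambda(t)$-flat. Denote its heights by $\mathbf c(t)$.

We have $J\le a$, and $\dot a=a$ wherever $J<a$. Neither $J$ nor $a$ decreases faster than $e^{-kt/2}$. Also $a(t')\le e^{\sigma+t'-t}a(t)$ for $t'\le t$, so $\int_{t_0}^ta\le2\sigma\bar a$.

Let $\varepsilon$ denote quantities that are $O(e^{-cm})$. They absorb all powers of $D_i$ and $\sigma_i$. By (2.5), (2.10) and the definition of $\mathcal B$,
$$K\ge-\varepsilon\bar a,\qquad\dot K=K+2A-J+O(\varepsilon\bar a),\qquad A+|K|\le Ca+\varepsilon\bar a.\tag{2.13}$$

**Lemma 2.4.** *There is $i=i(x)\le i_*$ such that, with $D=D_i$, $\sigma=\sigma_i$ and $q'=q/(q-1)<2$, the following holds. Suppose $J(t)=a(t)$ and $\sigma/2\le\log(1/\lambda(t))\le\sigma-k$. Then at some $t'\in[t,t+1]$,*
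$$\big\|\,p|\xi|\,\big\|_{L^{q'}(G\mu)}\ge cD^{-4}\sqrt{a(t)} .$$

*Proof.* List the gaps $c^\alpha_{j+1}(t_0)-c^\alpha_j(t_0)$ as $d_1\le\dots\le d_{i_*}$, and put $d_0=0$, $d_{i_*+1}=\infty$. Stage $i$ begins at $t_i$. It ends at the first $t_{i+1}\ge t_i$ at which either $\lambda=e^{-\sigma_i}$, in which case we stop, or $D_{i+1}\bar a\ge d_{i+1}^2$.

Let $\Xi=|\mathbf c(t)-\mathbf c(t_0)|^2+\bar a$. We claim that
$$d_i^2+\Xi\le D_i^2a\ \text{ at }t_i\quad\Longrightarrow\quad\Xi\le D_i^5a\ \text{ on }[t_i,t_{i+1}].\tag{2.14}$$
The hypothesis holds for $i=0$, and the conclusion gives the hypothesis for the next stage. To prove (2.14), write $D=D_i$ and $\sigma=\sigma_i$. We may assume $t_{i+1}>t_i$. By continuity, we may work on an initial part of the stage where $\Xi\le D^6a$.

*A height moment.* In each coordinate, join the initial heights across the gaps $d_1,\dots,d_i$, and choose one representative in each resulting group. Each current height is within $CD^4\sqrt a$ of its representative. This is much smaller than $\varrho=\min(\sqrt\tau,d_{i+1}/4)$.

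Let $\vartheta$ be smooth and concave, with $\vartheta(s)=s$ for $s\le1$ and $\vartheta$ constant for $s\ge2$. Let $\delta_\alpha$ be the distance from $y^\alpha$ to the representatives in that coordinate. Put
$$F=\sum_\alpha\varrho^2\vartheta(\delta_\alpha^2/\varrho^2),\qquad W=\bar a(t_i)+d_i^2+\int FG\,d\mu,\qquad I=\frac14\int\nabla F\cdot S\xi\,G\,d\mu .$$
Then $|\nabla F|^2\le4F$, and Lemma 2.2(b) gives $\|\sqrt F\|_{L^q(G\mu)}\le CD^4\sqrt a$.

By Hölder's inequality, the last integral in (2.3) is $O(\varepsilon a)$. By Lemma 2.2(b), so are the contributions of $\dot F$ and of the set where some $\delta_\alpha\ge\sqrt\tau$. Hence (2.3), (2.4) and Cauchy–Schwarz give
$$I^2\le W\dot A,\qquad|\dot W-2I|+|I-J|\le\mathcal E:=\varepsilon a+C\tau E^{\rm far}_\tau(x).\tag{2.15}$$
The last term is absent if $i=i_*$.

If $i<i_*$, then $d_{i+1}\ge e^{\gamma_i}\sqrt{\bar a}$ and $\Xi\le D^6a$ on all of $[t_0,t]$. So Lemma 2.3 applies there and gives $\dot K+\sigma^{-3}\tau E^{\rm far}_\tau\le\sigma^{-10}a$. Integrate this and use $K\ge-\varepsilon\bar a$. In either case,
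$$\int_{t_i}^t\mathcal E\le C\sigma^{-6}\bar a(t)\le\sigma^{-4}a(t).\tag{2.16}$$

*First, $\bar a\le C(W+a)$.* Let $\bar a(t)=a(t')$. The cases $t'\le t_i$ and $t'\ge t-1$ are immediate. Otherwise $J(t')=a(t')$, so $\int_{t'}^{t'+1}J\ge c\bar a(t)$. Now integrate $\dot W\ge2J-2\mathcal E$.

*Second, $W\le CD^4a$.* Choose $D'=CD^2$ with $W(t_i)\le D'a(t_i)$. Consider an interval $[t',t'']$ on which $W\ge D'a$, with equality at $t'$. On it, $\log W$ changes by at most $1/4$ on each unit interval. Since $a(t'')\ge e^{t''-t'-\sigma}a(t')$, its length is at most $2\sigma$. We may assume that its length exceeds $2$.

The equation $\dot a=a$ cannot hold throughout $[t',t'+1]$, so $J=a$ somewhere in that interval. Thus $\int_{t'}^{t'+2}I\ge ca(t')$, and (2.15) gives $A\ge cW/D'^2$ at $t'+2$.

Put $Y=W-2K$. By (2.13), $Y$ is comparable to $W$ and $Y\ge4A$. Minimizing over $I$, we find
$$\frac d{dt}\log\frac AY\ge\frac{I^2}{AW}-\frac{4I-4A-2K+C\mathcal E}Y\ge\frac{2K(Y-4A)}{Y^2}-\frac{C\mathcal E}Y\ge-\frac{C\mathcal E}W .$$
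By (2.16), used on unit intervals, the last term has integral $O(\sigma^{-3})$. Therefore $W\le CD'^2A\le CD^4a$ at $t''$.

Finally, each current height is within $C\sqrt{W+a}$ of its representative, by (L) and Poincaré's inequality. Hence $\Xi\le CD^4a$, which proves (2.14).

Let $i$ be the stage at which we stop. For $t$ as in the lemma, $[t,t+1]$ lies in this stage. By (2.15) and (2.16), $I\ge ca(t)$ at some point of that interval. Conclude using $I\le C\|\sqrt F\|_{L^q(G\mu)}\|p|\xi|\|_{L^{q'}(G\mu)}$. ∎

### 2.6 Packing

Fix $i$, write $D=D_i$ and $\sigma=\sigma_i$, and consider the points $x\in\mathcal B$ with $i(x)=i$. For $\sigma/2\le s\le\sigma-k$, let $r_s(x)^2$ be the largest $\tau$ at which $\lambda=e^{-s}$. There $J=a$. Put
$$U_s=\bigcup_xB_{Dr_s(x)}(x),\qquad\Omega_s=\{E^*(\cdot,0)>D^{C_3}e^{-s}\}.$$

Write $r=r_s(x)$. The maximal inequality and (2.2) give
$$T_\#\mu(B_{Dr}(x)\cap\Omega_s)\le C(Dr)^k(D^{-C_3}+e^{-s}).$$
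Take $C_3$ large. Since $q'<2$, Hölder's inequality shows that this set can be discarded in Lemma 2.4. So can the Gaussian tail outside $B_{Dr}(x)$. Consequently
$$E(B_{Dr}(x)\setminus\Omega_s)\ge cD^{-8}e^{-s}r^k\ge D^{-C}E(B_{5Dr}(x)).$$

Moreover $U_{s'}\subset U_s\cap\Omega_s$ when $s'\le s-C\log D$. Vitali's lemma then gives $E(U_{s'})\le(1-D^{-C})E(U_s)$. These constants do not depend on $C_*$. For large $C_*$, iteration yields
$$E(U_{\sigma/2})\le e^{-D^2}\nu(B_8).$$

Since $\lambda(t_0)\ge c\eta^{k+1}$, each of our points is the centre of a ball of $E$-density at least $c\eta^{k+1}$. This ball lies in $U_{\sigma/2}$, because balls of radius at least $r_{\sigma/2}(x)$ have density at most $Ce^{-\sigma/2}$. So these points have measure at most $C\eta^{-k-1}e^{-m^2}\nu(B_8)$. This proves (2.12), and with it Theorem 2.1. ∎

## 3. A curved reference surface

Let $\Sigma$ be a graph with small slope and bounded $C^{10}$ norm. Denote its mean curvature by $H$ and its shape operators by $A_w$. Let $\pi$ be the nearest point projection. From now on,
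$$w=z-\pi(z),\qquad T=T_{\pi(z)}\Sigma,\qquad h'=h-H,$$
and $\mathsf B,p$ are defined using this $T$. Functions on $\Sigma$ are extended by composition with $\pi$. From $D\pi=(I-A_w)^{-1}T$ we get
$$\begin{gathered}\nabla\tfrac12|w|^2=w,\qquad\operatorname{div}_Sw=p^2-w\cdot H+O(|w|^2+|w|p^2),\\ \operatorname{Jac}_S\pi=e^{w\cdot H}\big(1-\tfrac12p^2+O(p^4+|w|^2)\big).\end{gathered}\tag{3.1}$$
Accordingly, set
$$M=\pi_\#(e^{w\cdot H}\mu)-Q\operatorname{vol}_\Sigma,\qquad\Phi=2M-\pi_\#(p^2\mu).$$

**Proposition 3.1.** *Let $V$ be an integral varifold over a geodesic ball $B_{100\ell}\subset\Sigma$, with $h\in L^2$, bounded density ratios, and $|w|\le\ell^3$ on its support. Suppose $|\pi_\#\mu(B_\ell)/(\omega_k\ell^k)-Q|\le\frac13$. If $\ell$ is small, then*
$$|M|(B_\ell)\le C\int p^2+|w|^2+\ell^{1/2}|h'|^2\,d\mu,$$
$$\int\phi\,d\Phi\le C\int|\log\ell|^{-10}p^2+|w|^2+\ell^{1/2}|h'|^2\,d\mu$$
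*whenever $0\le\phi\in C_c^2(B_\ell)$ and $|\nabla^j\phi|\le\ell^{-j}$ for $j\le2$.*

*Proof.* Both left sides are at most $C\ell^k$, so we may assume $\int|h'|^2\le\ell^{k-1/2}$. Let $\mathfrak e$ be the restriction of $\pi_\#((p^2+\ell|h'|^2)\mu)$ to $B_{50\ell}$. Testing $\delta V$ with a cutoff times $w$ shows that $\mathfrak e$ has mass $|\mathfrak e|\le C\ell^{k+1/2}$.

For small $\lambda\ge\ell^{1/4}$, let $\Omega$ be the set where the maximal function of $\mathfrak e$ exceeds $\lambda$. Then $|\Omega|\le C|\mathfrak e|/\lambda=o(\ell^k)$.

At $x\in B_{2\ell}\setminus\Omega$, use flat coordinates over $T_x\Sigma$. On a ball of radius $r\le10\ell$ about $x$, the flat projection moves $z$ and $\pi(z)$ to points at distance $O(r|w|)$, and the two squared tilts differ by $O(\ell)$. The normalized flat tilt excess is therefore $O(\lambda)$. The normalized first variation is $O(\ell^{1/2})$. By (L), iterated as in (2.2), the normalized flat measure $\nu$ is $O(\lambda)$ at all radii up to $\ell$.

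It follows that on $B_{2\ell}\setminus\Omega$ the measure $\pi_\#\mu$ has density $Q+O(\lambda)$. As in (2.8), formula (3.1) gives there
$$|M|\le C\pi_\#((p^2+|w|^2)\mu),\qquad\Phi\le C\pi_\#((\lambda p^2+|w|^2)\mu).$$
A Whitney covering gives $|M|(\Omega\cap B_\ell)\le C|\Omega|$. Taking $\lambda$ to be a small constant proves the first estimate.

For the second, take $m=10\log|\log\ell|$ and $\lambda=ce^{-f(m)}$. Tameness gives $\lambda=\ell^{o(1)}$. Let $\phi_j$ be a Whitney partition of unity on $\Omega$, with radii $r_j$. Apply Theorem 2.1 to $\phi\phi_j$ over the tangent plane at a nearest point of $\Omega^c$. Passing to flat coordinates costs $C\ell r_j^k$, so
$$\int\phi\phi_j\,d\Phi\le C\big(e^{-m}\lambda+e^{f(m)}\ell^{1/2}\big)r_j^k\le Ce^{-m}\lambda r_j^k .$$
The sum over $j$ is at most $Ce^{-m}|\mathfrak e|$. ∎

## 4. Brakke's inequality near a smooth family

We return to flows, so that $d\mu=d\mu_t\,dt$. Recall that $h\perp S$ [B, 5.8]. Put $\mathcal L\eta=\eta_t-S:\nabla^2\eta+u\cdot\nabla\eta$. For $\eta,\phi\ge0$, completing the square in (1.1) gives
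$$\mu_t(\eta\phi)\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\phi\mathcal L\eta+\eta\Big(\phi_t+S:\nabla^2\phi+\frac{|S^\perp\nabla\phi|^2}\phi+\frac{|u|^2\phi}4\Big)d\mu.\tag{4.1}$$

With localized heat kernels, this is Huisken's monotonicity formula. We use its standard local consequences ([E], [KT, §6]):

- Density ratios are bounded, and $\operatorname{spt}\mu_t\times\{t\}\subset\operatorname{spt}\mu$ at interior times.
- Parabolic balls of radius $r$ centred on $\operatorname{spt}\mu$ have measure comparable to $r^{k+2}$.
- Nonnegative functions with $\mathcal L\eta\le C\eta$ satisfy the mean value inequality on $\operatorname{spt}\mu$.

Let $\Sigma=(\Sigma_t)$ be a family of graphs as in §3, bounded in $C^{10}$ in $(x,t)$, with normal velocity $v_\Sigma$. The measures $M$ and $\Phi$ now include $dt$. Put
$$u_\Sigma=u(\pi,t,T),\qquad R=H+u_\Sigma-v_\Sigma,$$
and let $|R|_2$ be the sum of the norms of the derivatives of $R$ of order at most two. Since $\partial_t|w|^2=-2w\cdot v_\Sigma$, (3.1) gives, for small $|w|$,
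$$\mathcal L|w|^2\le-p^2+C|w|^2+|R|^2.\tag{4.2}$$
The flow will always lie in a thin tube about $\Sigma$, so we omit cutoffs in the normal directions.

For $\phi$ compactly supported in space-time and a vector field $Y$, define
$$\mathcal K=\mathcal L\phi+\operatorname{div}_S(\phi Y)+\tfrac14\phi|S^\perp Y-u|^2,\qquad Z=h-\tfrac12(S^\perp Y-u).$$
The first variation formula shows that $\int(\mathcal K-\phi|Z|^2)\,d\mu$ is the right side of (1.1). Hence
$$\int\phi|Z|^2\,d\mu\le\int\mathcal K\,d\mu\qquad\text{if }\phi\ge0.\tag{4.3}$$
On any smooth family with normal velocity $v$, the same computation gives the identity
$$\int\mathcal K=\int\phi|Z|^2+(S^\perp\nabla\phi-\phi h)\cdot(h+u-v).\tag{4.4}$$

Put $\mathsf P=T^\perp ST$, and expand at $w=0$, $S=T$:
$$e^{-w\cdot H}\mathcal K=\mathcal K_0+\mathfrak a\cdot w+\mathfrak b:\mathsf P+\mathcal K_2 .$$
Here $\mathcal K_0,\mathfrak a,\mathfrak b$ live on $\Sigma$, and $\mathcal K_2=O(|w|^2+p^2)$. Let $\mathcal K_1=\mathfrak a-\operatorname{div}_\Sigma\mathfrak b$.

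**Lemma 4.1.** *We have*
$$\int\mathcal K\,d\mu=Q\int_\Sigma\mathcal K_0+\int\mathcal K_0\,dM+\int\big(\mathcal K_1\cdot w+e^{w\cdot H}\mathcal K_2+\mathrm{Err}\big)\,d\mu,$$
$$|\mathrm{Err}|\le C(|\mathfrak a|+|\mathfrak b|+|\nabla\mathfrak b|)\,|w|\,(|w|+p+p|h'|).$$
*Moreover, $\int_\Sigma\mathcal K_0$ and $\int_\Sigma\mathcal K_1\cdot\omega$ are the value and the derivative at $s=0$ of (4.4) on the normal graphs of $s\omega$.*

*Proof.* The field $X=\mathfrak b^*w$ takes values in $T$, and
$$\operatorname{div}_SX=\operatorname{div}_\Sigma\mathfrak b\cdot w+\mathfrak b:\mathsf P+O\big((|\mathfrak b|+|\nabla\mathfrak b|)|w|(|w|+p)\big).$$
Its integral equals $-\int h\cdot X\,d\mu$, and $|h\cdot X|\le|h|\,p\,|X|$ because $h\perp S$. This proves the formula. On the graph of $s\omega$ we have $M=O(s^2)$, with multiplicity one, and $\mathsf P=s\nabla^\perp\omega+O(s^2)$. This proves the last assertion. ∎

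## 5. A moving centre manifold

### 5.1 Good points

Call $(z,t)\in\operatorname{spt}\mu$ *good* if:

- $V_t$ is integral and has a tangent plane of multiplicity $Q$ at $z$;
- the set where the multiplicity equals $Q$ has parabolic $\mu$-density one at $(z,t)$;
- the parabolic blow-ups converge to that static $Q$-fold plane, locally uniformly in time.

The lower bound for $\mu$ then gives convergence of the supports too.

Almost every point is good. Indeed, $\mu$ is locally doubling, so differentiation of measures applies. The right side of (1.1) is a nonnegative distribution and hence a measure $\mathfrak D$. At a.e. point, $\mathfrak D+|h|^2\mu$ gives parabolic $r$-balls mass $O(r^{k+2})$. After rescaling, each function $s\mapsto\mu_s(\phi)$ has variation $O(r)$ on bounded intervals. So convergence of the central slice implies convergence of all slices.

By the lower bound for $\mu$ and a covering argument, a $\mu$-null subset of $\operatorname{spt}\mu$ has $\mathcal H^k$-null slices for a.e. $t$. The conclusions of Theorem A define a relatively open subset of $\operatorname{spt}\mu_t$. **It therefore suffices to prove them at a good point.**

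Place this point at the origin, with horizontal tangent plane. Rescale, and restrict to a large box, so that the flow is as close to that plane, and $u$ as small, as required below. For $X=(x,t)$ write $|X|=\max(|x|,|t|^{1/2})$ and $P_r(X)=B_r(x)\times(t-r^2,t+r^2)$.

Say that the flow has *multiplicity $Q$ on $P_r(X)$* if its mass ratio in $\mathbf C_{r/2}(x)$ is within $\frac14$ of $Q$ at all times of $P_r(X)$. There is $\epsilon_1>0$ with the following property.

**(M)** *If, in addition, $r|u|\le\epsilon_1$ and the support over $P_r(X)$ is within $\epsilon_1r$ of a horizontal plane, then the flow has multiplicity $Q$ on each $P_{r'}(X')\subset P_{0.99r}(X)$ with $r'\ge r/1000$.*

This follows by compactness, as in [I, §7]. At a.e. time, a limit of counterexamples is an integral varifold in a plane with mean curvature in $L^2$. It therefore has constant multiplicity, which must be $Q$. Since $\mu_t(\phi)-Ct$ decreases, convergence is locally uniform in time.

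### 5.2 Approximation by solutions

A *solution* is a function $g(x,t)$ whose graphs move with velocity $h+u$. Such functions solve a quasilinear parabolic system with scalar principal part. Call a solution on $P_r(X)$ *admissible* if, after rescaling to $P_1$, its derivatives of orders one to three are bounded by a fixed constant much smaller than $\epsilon_1$. Put
$$\delta(X,r)=\inf_{g\text{ admissible}}\ \sup\{|y-g(x,t)|:(x,y,t)\in\operatorname{spt}\mu,\ (x,t)\in P_r(X)\}.$$

We use two standard facts from parabolic theory [LSU].

**(P1)** A solution of a smooth linear system of this type, such as the difference of two admissible solutions, is bounded in each interior $C^j$ norm by any fixed negative norm.

**(P2)** A function on $P_1$ with small derivatives whose residual has small $C^1$ norm $\varsigma$ is within $C\varsigma$ of a solution on a smaller cylinder. This follows from the inverse function theorem for the Cauchy–Dirichlet problem, after cutting off the residual.

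**Lemma 5.1.** *Suppose the flow has multiplicity $Q$ on $P_1$ and lies within a small distance $\delta$ of an admissible solution $g$. Relative to $\Sigma=\operatorname{graph}g$:*

*(a) $\sup_{P_{3/4}}|w|^2+\int_{P_{3/4}}p^2\,d\mu\le C\int_{P_1}|y-g|^2d\mu$, the supremum being over the support.*

*(b) $\int_{P_{1/2}}|h'|^2d\mu+|M|(P_{1/2})\le C\delta^2$.*

*(c) There is a solution $g'$ on $P_{1/8}$, called a centred fit, with $\|g'-g\|_{C^j}\le C_j\delta$ and*
$$\Big|\int\zeta(x,t)(y-g')\,d\mu\Big|\le C\delta^2\|\zeta\|_{C^6}\qquad(\zeta\in C_c^6(P_{1/8})).$$

*(d) Consider two cylinders of comparable size satisfying these hypotheses. On interior parts of the common domain of their centred fits, the two functions $g$ differ by $O(\delta)$, and the two centred fits by $O(\delta^2)$, in every $C^j$.*

*Proof.* (a) follows from (4.1), (4.2) and the mean value inequality.

(b) Take $\phi=\chi^2e^{w\cdot H}$, with $\chi$ a cutoff on $\Sigma$, and $Y=2H+u_\Sigma$. On $\Sigma$, the quantities $Z$, $S^\perp\nabla\phi-\phi h$ and $h+u-v$ all vanish. By (4.4), $\int_\Sigma\mathcal K_0=0$ and $\mathcal K_1=0$. Also $|Z-h'|\le C(p+|w|)$.

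By iterating (M), we may apply Proposition 3.1 with $\ell=\delta^{1/4}$. Together with (4.3) and Lemma 4.1, it gives, for fixed $r<r'<\frac34$,
$$\int_{P_r}|h'|^2d\mu+|M|(P_r)\le C\delta^2+C\delta^{1/8}\int_{P_{r'}}|h'|^2d\mu .$$
Inequality (1.1) bounds $\int_{P_{3/4}}|h|^2d\mu$ by a constant. Iterating sixteen times proves (b).

(c) Add $\pm w\cdot\zeta$ to $\phi$, where $\zeta$ is a normal field supported in $\{\chi=1\}$ with $\|\zeta\|_{C^3}\le1$. By (4.4), $\mathcal K_1$ becomes $\pm\mathsf L^*\zeta$, where $\mathsf L$ is the linearization of $h+u-v$ at $\Sigma$. Hence $\bar w=Q^{-1}\pi_\#(w\mu)$ satisfies $\mathsf L\bar w=O(\delta^2)$ in the dual of $C^3$.

Solve this inhomogeneous equation by duality, using Schauder estimates for $\mathsf L^*$. In the interior we obtain $\bar w=\omega+O(\delta^2)$ in the dual of $C^6$, where $\mathsf L\omega=0$. By (P1), $\|\omega\|_{C^j}\le C_j\delta$. The normal graph of $\omega$ has residual $O(\delta^2)$, and (P2) corrects it to a solution $g'$. Finally,
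$$y-g'=(-Dg,I)(w-\omega)+O(\delta^2),$$
and $\pi_\#\mu-Q\operatorname{vol}_\Sigma$ has mass $O(\delta)$. This gives the stated estimate.

(d) The two graphs are $O(\delta)$ apart over $\pi(\operatorname{spt}\mu)$, whose complement has measure $O(\delta^2)$ by (b). Apply (P1). For the centred fits, (b) and (c) then bound their difference by $O(\delta^2)$ in the dual of $C^6$. Apply (P1) again. ∎

We write $O(r^\infty)$ for a quantity that is $O(r^j)$ for every $j$.

**Lemma 5.2.** $\delta(0,r)=O(r^\infty)$.

*Proof.* It suffices to show $\delta(0,r/100)=o(\delta(0,r))$, and we may assume $\delta(0,r)>0$. Rescale $P_r$ to $P_1$ and let $r\to0$. By (P2), $\delta:=2\delta(0,r)/r\to0$. Let $g'$ be the centred fit of an admissible solution within $\delta$ of the flow, and put $\mathsf w=(y-g')/\delta$.

On the support, $\mathsf w$ is bounded. Both $S\nabla(y-g')$ and $\mathcal L(y-g')$ vanish when $(z,S)$ is tangent to the graph of $g'$. So Lemma 5.1(a) bounds $S\nabla\mathsf w$ and $\mathcal L\mathsf w$ in $L^2(\mu)$.

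Apply (4.1) with $\eta=C\pm\mathsf w^\alpha$ and a fixed cutoff $\phi(x)$. Since $\mu_t(\phi)$ converges uniformly to a constant, the functions $t\mapsto\mu_t(\phi\mathsf w)$ are asymptotically equicontinuous. They tend weakly to zero by Lemma 5.1(c), and hence locally uniformly.

At a point $z$ where $V_t$ has density $Q$, apply the elliptic monotonicity formula with weight $C-|\mathsf w-\mathsf w(z)|^2$. For fixed small $s$, it gives
$$s^{-k}\!\int_{B_s(z)}|\mathsf w-\mathsf w(z)|^2d\mu_t\le o(1)+C\int_0^s\rho^{-k}\!\int_{B_\rho(z)}(|S\nabla\mathsf w|+|h|)\,d\mu_t\,d\rho .$$
Such points carry all but $o(1)$ of $\mu$. By the density bound, the $\mu$-integral of the last term is at most $Cs$. The smooth local averages of $\mathsf w$ tend to zero, so $\limsup\int_{P_{1/20}}|\mathsf w|^2d\mu\le Cs$. Let $s\to0$ and apply Lemma 5.1(a) to $g'$. ∎

### 5.3 Gluing

Fix a small $\epsilon>0$. By Lemma 5.2, we may rescale so that $\delta(0,r)\le\epsilon'r^{40}$ for $r\le200$, with $\epsilon'\ll\epsilon$. For $X'\in P_2$ and $r\le1$, say that $(X',r)$ *fails* if $\delta(X',r)>\epsilon r^{40}$. Define the $\frac1{100}$-Lipschitz function
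$$\ell(X)=\sup\{(r-|X-X'|/100)_+:(X',r)\text{ fails}\},\qquad\sup\emptyset=0 .$$

If $(X',r)$ fails and $\ell(X')\le2r$, call $P_{100r}(X')$ a *stopping cylinder of size $r$*. On it, $\ell\le3r$. These cylinders cover $\{\ell>0\}$: at $X$, choose a pair attaining at least half the supremum.

If a stopping cylinder of size $r$ contains $X\in P_1$, then $\epsilon r^{40}<\delta(0,|X|+101r)$. Hence
$$r\le10^{-4}|X|\qquad\text{and}\qquad r=O(|X|^\infty).\tag{5.1}$$

For $r>\ell(X)$, no pair $(X,r')$ with $r'\ge r$ fails. By (M), the flow has multiplicity $Q$ on $P_r(X)$. Summing Lemma 5.1(d) over dyadic scales bounds the corresponding centred fits by $C\epsilon$ in $C^{11}$.

Cover $P_{1/2}$, with bounded overlap, by cylinders whose radii equal $\max(\ell,\varsigma)$ at their centres. On each, take a centred fit from the scale $1000$ times larger. Glue these fits with a partition of unity. By Lemma 5.1(d), neighbouring fits at scale $r$ differ by $C_jr^{79-j}$ in derivatives of parabolic order $j$. Letting $\varsigma\to0$ along a subsequence gives a function $g$ with $\|g\|_{C^{10}}\le C\epsilon$.

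**From now on $\Sigma$ is the graph of this $g$.** It satisfies
$$|w|\le C\ell^{40}\ \text{ on }\operatorname{spt}\mu,\qquad|R|_2\le C\ell^{73}.\tag{5.2}$$

For a stopping cylinder, $\ell$ is comparable to $r$ on $P_{2r}(X')$. There $g$ is within $C\epsilon^2r^{79}$ of an admissible solution. Failure and Lemma 5.1(a) therefore imply
$$\int_{P_{2r}(X')}|w|^2d\mu\ge c\epsilon^2r^{80+k+2}.\tag{5.3}$$

Suppose a weight $\omega>0$ varies by a bounded factor on the fivefold enlargement of every stopping cylinder that meets a set $\mathcal D$. Let $\mathcal D^+$ be the union of those cylinders. Then (5.2), (5.3) and Vitali's lemma give
$$\int_{\mathcal D}\omega|R|_2^2\,d\mu\le C\int_{\mathcal D^+}\omega|w|^2d\mu.\tag{5.4}$$

Finally, on $P_{r/8}$ the function $g$ is within $O(r^\infty)$ of the approximating solutions of Lemma 5.2. By interpolation this holds in $C^2$. So Lemma 5.1 gives
$$\int_{P_r}\mathsf e\,d\mu=O(r^\infty),\qquad\mathsf e:=|w|^2+p^2+|h'|^2+|R|_2^2.\tag{5.5}$$

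## 6. Unique continuation

Let $d$ be the geodesic distance in $\Sigma_t$ from the point over $x=0$. Take $N_0$ large, and put $\rho_0=e^{-N_0/2}$ and $\tau_N=\rho_0^2N^{-5}$. Consider the statement

**$\mathrm H(\rho,N)$:** *every stopping cylinder meeting $\{d<\rho,\ |t|<\tau_N\}$ has size at most $e^{-N}$.*

By (5.1), $\mathrm H(\rho_0,N_0)$ holds.

**Proposition 6.1.** *For $N\ge N_0$ and $0.9\rho_0\le\rho\le\rho_0$, $\mathrm H(\rho,N)$ implies $\mathrm H(\rho(1-4/N),2N)$.*

*Proof.* Write $\rho_j=\rho(1-j/N)$ for $j>0$. Here $o(1)$ refers to $N_0\to\infty$, uniformly in $N$.

*Step 1: the weight.* For $0<\tau=-t<\tau_N$, put
$$L=\log\frac1{N^5\tau}\ge N_0,\qquad\theta=L^{-2},\qquad\kappa=\frac{N^5e^{-2/L}}\tau,\qquad F=\kappa-\frac{1+\theta}\tau>0.$$
Then $\partial_t\kappa=(1+2\theta)\kappa/\tau$. Let
$$\psi=\psi_0(\tau)-\frac{d^2}{4\tau},\qquad-\psi_0'=F+\frac k{2\tau},$$
with the additive constant chosen so that $\max4\tau\psi_0=\rho^2$.

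Since $-\tau\psi_0'=(1+o(1))N^5$, this maximum is attained at $\tau_1=(\frac14+o(1))\rho^2N^{-5}$, and $\psi_0$ vanishes at $(e+o(1))\tau_1<\tau_N$. So $\{\psi>0\}$ lies in the region of $\mathrm H(\rho,N)$.

Put $\Gamma=(N^5L/\tau)^{1/2}\le1/\tau$. On $\{\psi>0\}$ we have $d/\tau\le C\Gamma$ and $|X|\le C(N^5\tau)^{1/4}$. There, on $\Sigma$,
$$\nabla^2\psi=-\frac1{2\tau}\mathrm{Id}+O(\Gamma),\qquad\psi_t+\Delta\psi+|\nabla\psi|^2=F+O(\Gamma).\tag{6.1}$$

A stopping cylinder through such a point has size at most $\min(e^{-N},|X|^{100})\le\tilde\ell/10$, where
$$\tilde\ell=e^{-N/4}\tau^{12}.$$
Thus Proposition 3.1 applies at scale $\tilde\ell$ on a.e. slice, and $\Gamma^2|w|\le1$. All our weights vary by a factor $1+o(1)$ on that scale.

*Step 2: expansion.* Apply (4.3) and Lemma 4.1 with
$$\Psi=\psi+w\cdot H-\tfrac14\kappa|w|^2,\qquad\phi=\chi e^\Psi,\qquad Y=2\nabla\Psi+u_\Sigma .$$
Here $\chi=\chi_0(\psi)\chi_0(\tau/\varsigma)$, where $\chi_0$ rises smoothly from $0$ to $1$ on $[1,2]$, and $\varsigma>0$ is small.

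On $\Sigma$ we have $Z=0$ and $S^\perp\nabla\phi=\phi H$. By (4.4), $\int_\Sigma\mathcal K_0=0$. The first variation of (4.4) is the integral of $R$ against the variation of $S^\perp\nabla\phi-\phi h$, which is a spatial second order operator in $\omega$. Hence
$$|\mathcal K_1|\le C\Gamma^2e^\psi|R|_2 .$$

Where $\chi=1$,
$$\mathcal K=e^\Psi\Big(\Psi_t+S:\nabla^2\Psi+|\nabla\Psi|^2+u_\Sigma\cdot\nabla\Psi+\operatorname{div}_Su_\Sigma+\tfrac14|S^\perp u_\Sigma-u|^2\Big).$$
In the chain rule for $\psi\circ\pi$, the Hessian of $\psi$ is composed with $D\pi=(I-A_w)^{-1}T$. It therefore sees $S$ only through $TST=T-\mathsf B$. The remaining term has coefficients $O(\Gamma)$. Also $w\perp\nabla(\psi\circ\pi)$.

Put $\mathsf q=p^2+\Gamma^2|w|^2$. Then (3.1) and (6.1) give
$$\mathcal K_0=e^\psi(F+O(\Gamma)),\qquad|\mathfrak a|+|\mathfrak b|+|\nabla\mathfrak b|\le C\Gamma^2e^\psi,$$
$$\begin{aligned}e^{-\psi}\mathcal K_2&=\Big(\frac1{2\tau}-\frac\kappa2\Big)p^2+\frac14(\kappa^2-\kappa F-\kappa_t)|w|^2+O(\Gamma\mathsf q)\\&=-\frac F2p^2-\frac\theta{4\tau}\big(2p^2+\kappa|w|^2\big)+O(\Gamma\mathsf q).\end{aligned}$$

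*Step 3: absorption.* The two leading terms containing $F$ combine to $\frac12\int\chi e^\psi F\,d\Phi$, whose weight is nonnegative. Estimate this integral, and the error $\int\Gamma e^\psi d|M|$, by Proposition 3.1 and a partition of unity at scale $\tilde\ell$. Estimate $\mathcal K_1\cdot w$ by Young's inequality and (5.4). We obtain
$$\int\chi e^\psi\Big(|Z|^2+\frac\theta\tau(p^2+\kappa|w|^2)\Big)d\mu\le C\int_{\{\chi=1\}}e^\psi\Big(\Gamma\mathsf q+\frac{\kappa\,p^2}{|\log\tilde\ell|^{10}}+\Gamma^2\tilde\ell^{1/2}|h'|^2\Big)d\mu+\mathcal C .$$
Here $\mathcal C$ collects the cutoff terms. It is at most the integral of $Ce^\psi\tau^{-C}\mathsf e$ over
$$\{0<\psi<3\}\cup\{\psi>0,\ \varsigma/2<\tau<3\varsigma\}.$$

The three terms in the integral on the right are absorbed by the left side:

- $\Gamma\mathsf q\le2\Gamma L(p^2+\kappa|w|^2)$, and $\tau\Gamma L=e^{-L/2}L^{3/2}=o(\theta)$.
- $|\log\tilde\ell|\ge N/4+L$, so $\tau\kappa|\log\tilde\ell|^{-10}=o(\theta)$.
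- $|h'|^2\le2|Z|^2+C\Gamma^2\mathsf q$, and $\Gamma^4\tilde\ell^{1/2}=o(1)$.

By (5.5) and $\tau\ge c|X|^4N^{-5}$, the first part of $\mathcal C$ is at most $N^C$. The second part tends to zero as $\varsigma\to0$, again by (5.5), since $e^\psi\le\tau^{-2N^5}$. Therefore
$$\int_{\{\psi\ge2\}}e^\psi|w|^2d\mu\le N^C.$$
On $\mathcal W=\{d\le\rho_1,\ |\tau-\tau_1|\le\tau_1N^{-2}\}$ we have $\psi\ge cN^4$. Hence
$$\int_{\mathcal W}|w|^2d\mu\le e^{-cN^4}.\tag{6.2}$$

*Step 4: forward in time.* Use (4.1) and (4.2) with $\eta=|w|^2$ and $\phi=\chi^2e^\varphi$, where
$$\varphi=N^{5/2}\rho_0^{-2}(\rho_2^2-d^2)-C_1t/\tau_N-N^3(2t/\tau_N-1)_+^3 .$$
Now $\chi$ equals $1$ on $\{d\le\rho_2,\ -\tau_1\le t\le0.8\tau_N\}$ and is supported in
$$\{d\le\rho_{3/2},\ -\tau_1(1+\tfrac12N^{-2})\le t\le0.9\tau_N\}.$$

We have $|\nabla\varphi|^2+|\nabla^2\varphi|\le C/\tau_N$. For a large constant $C_1$, the coefficient of $|w|^2$ where $\chi=1$ is therefore at most $-e^\varphi/\tau_N$. By (5.4), this absorbs the term $|R|^2$ there.

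All remaining terms are supported either where $\varphi\le C$ or in $\mathcal W$. By (6.2), they total at most $e^{CN}$. Since $\varphi\ge cN^{3/2}$ on $\mathcal D=\{d\le\rho_3,\ |t|\le\tau_N/10\}$,
$$\int_{\mathcal D}|w|^2d\mu\le e^{-cN^{3/2}}.$$

A stopping cylinder meeting $\{d<\rho_4,\ |t|<\tau_{2N}\}$ has size at most $e^{-N}$, so it lies in $\mathcal D$. By (5.3), its size is at most $e^{-2N}$. ∎

**Proof of Theorem A.** Iterate Proposition 6.1 with $N=2^jN_0$. The radii remain above $0.9\rho_0$. Hence, near the origin,
$$\ell(x,t)\le C\exp(-c|t|^{-1/5}),\qquad\ell(x,0)=0 .$$
By (5.2), $\operatorname{spt}\mu_0\subset\Sigma_0$ locally, and $R=0$ at time $0$. The flow has multiplicity $Q$ at every scale greater than $\ell$. Together with integrality, this gives $V_0=Q|\Sigma_0|$ locally. Together with (5.2), it gives assertion 2.

It remains to show that $\Sigma_0$ is smooth. Uniformly for $X=(x,0)$ near the origin, the residual of $g$ on $P_{2r}(X)$ is $O(r^\infty)$. By (P2), $g$ is within $O(r^\infty)$ of a solution $g_r$ on $P_r(X)$. By (P1), $g_r-g_{2r}=O(r^\infty)$ in every $C^j$ on $P_{r/2}(X)$. So all derivatives of $g_r$ are bounded there, independently of $r$. Thus $g(\cdot,0)$ has uniform local polynomial approximations of every order, and it is $C^\infty$ by Campanato's criterion. ∎

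Corollary B follows by embedding the manifold isometrically and applying Theorem A to the static flow. The forcing is minus the trace over $S$ of the second fundamental form of the embedding, extended smoothly [T, §7].

## 7. Proof of Proposition C

It suffices to construct curves in the plane and take products with $\mathbb R^{k-1}$.

(a) We use a nonlinear version of Tychonoff's construction. See [HZ] for related examples. For formal series $f=\sum f_i(t)x^i/i!$ with smooth coefficients, put
$$\|f\|=\sum_{i,j}\frac{2^{-i}\sup|f_i^{(j)}|}{(i+2j)!}.$$
This is a Banach algebra norm, because $\binom i{i'}\binom j{j'}\le\binom{i+2j}{i'+2j'}$. Series of finite norm are smooth on $\{|x|<\frac12\}$ and analytic in $x$. Let $\mathcal I$ denote integration in $x$ from $0$. Then $\|\mathcal I f\|\le\frac12\|f\|$ and $\|\mathcal I^2f_t\|\le\frac14\|f\|$.

Choose $b(t)\ge0$, vanishing exactly on $\mathcal T$ and to infinite order there, with $\|b'\|\le\frac18$. A sum of bump functions of Gevrey class $3/2$ with small coefficients will do. The map
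$$\omega\mapsto\big(1+(\mathcal I\omega)^2\big)\big(b'+\mathcal I^2\omega_t\big)$$
is a contraction of the ball $\|\omega\|\le\frac12$. It preserves the closed subspace of series whose coefficients vanish to infinite order on $\mathcal T$.

For its fixed point, $f=b+\mathcal I^2\omega$ solves the curve shortening equation $f_{xx}=(1+f_x^2)f_t$. Moreover $f(\cdot,t)\equiv0$ exactly when $t\in\mathcal T$. Take
$$V_t=|\operatorname{graph}f(\cdot,t)|+|\{y=0\}|.$$
For $t\notin\mathcal T$, analyticity shows that the two curves differ over every interval. Such times accumulate at every point of $\mathcal T$, which proves (a).

(b) Let $\mathcal T\subset[0,1]$ be a Cantor set of positive measure containing $0$ and $1$. Put $f=0$ on $\mathcal T$, and $f(x)=\exp(-1/((x-a)(b-x)))$ on each complementary interval $(a,b)$. Then $f$ is smooth and $|f^{(j)}|\le C_jf|\log f|^{2j}$. Define
$$u_0=-\frac{f''}{1+f'^2}\min(1,|y|/f)\,e_2,$$
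with $u_0=0$ where $f=0$. We have $|u_0|\le Cf|\log f|^4$ and $|\nabla u_0|\le C|\log f|^6$, so $u_0$ is $\alpha$-Hölder for every $\alpha<1$. Both the axis and the graph of $f$ satisfy $h+S^\perp u_0=0$. Their sum is a static flow that is singular at every point of $(\mathcal T\cap(0,1))\times\{0\}$. ∎
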